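\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Hy}{\mathcal H}
\newcommand{\Ell}{\mathcal E}
\newcommand{\Cl}{\mathfrak C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\sol}{\mathrm{sol}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{question}[ithm]{Question}
\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
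\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{para}[equation]{}

\begin{document}

\title[Congruence covers and radicals]{The essential dimension of congruence covers after adjoining radicals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi_{g,n}$ be the algebraic function whose values are the $n$-torsion points of a general principally polarized abelian variety of dimension $g$. Farb, Kisin and Wolfson showed that its number of variables cannot be lowered by accessory irrationalities of degree prime to $p$, where $p\mid n$. We prove lower bounds that allow $p$-th roots, and indeed all solvable accessory irrationalities: if $n$ has a prime factor $p\geq 5$, then at least $g$ variables are still needed. The same bound holds for Jacobians and for hyperelliptic Jacobians.

For a class of compact ball quotients the method is sharp, and gives \'etale covers of projective varieties of any dimension that remain incompressible after every solvable base change. We also compute the essential $\ell$-dimension of $\Phi_{g,p^r}$ for every odd prime $\ell$ modulo which $p$ has odd order.
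\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Classical reductions of algebraic equations, such as those of Bring, Hamilton and Klein, use radicals freely. This paper studies what radicals can do for the division equations of abelian varieties. Fix an algebraically closed field $K$ of characteristic $0$, and let $\Phi_{g,n}$ be the algebraic function whose values are the $n$-torsion points of a general principally polarized abelian variety of dimension $g$ over $K$.

\begin{question}\label{q:main}
Let $g,n\geq 2$. How many variables does $\Phi_{g,n}$ need if the change of variables may involve radicals?
\end{question}

To make this precise, let $X'\to X$ be a generically \'etale cover of an irreducible $K$-variety. Its \emph{essential dimension} $\ed(X'/X)$ is the least dimension of a variety from which it is generically pulled back \cite{BR}. An \emph{accessory irrationality} is a dominant, generically finite map $E\to X$ with $E$ irreducible. We write $\Mon(E/X)$ for the group of its Galois closure. For a class $\Cl$ of finite groups, put
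\[
\ed(X'/X;\Cl)=\min_{\Mon(E/X)\in\Cl}\ed(X'|_E/E),
\]
and write $\ed(X'/X;\sol)$ when $\Cl$ is the class of solvable groups. The minimum over all $E\to X$ of degree prime to $p$ is the \emph{essential $p$-dimension} $\ed(X'/X;p)$.

Let $\A_g$ be the coarse moduli space of principally polarized abelian varieties of dimension $g$, and $\A_{g,n}$ its cover of symplectic level $n$. As explained in \cite[\S1]{FKW}, one may replace $\Phi_{g,n}$ by this cover, so Question \ref{q:main} asks for $\ed(\A_{g,n}/\A_g;\sol)$. The main theorem of Farb, Kisin and Wolfson \cite{FKW} is that
\[
\ed(\A_{g,n}/\A_g;p)=\binom{g+1}{2}\qquad\text{for }p\mid n.
\]
Thus radicals of order prime to $p$ are of no help, but the theorem does not apply once $p$-th roots are allowed. Our first result allows all radicals.

\begin{ithm}\label{thm:main}
Let $g,n\geq 2$. If $n$ has a prime factor $p\geq5$, then
\[
\ed(\A_{g,n}/\A_g;\sol)\geq g.
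\]
For the remaining $n$, the left side is at least $g-1$.
\end{ithm}

We prove more, in two respects: the accessory irrationalities may be far from solvable, and $\A_g$ may be replaced by much smaller families. Call a class $\Cl$ of finite groups \emph{admissible} if it contains the abelian groups and is closed under subgroups, quotients and extensions. The solvable groups form the smallest admissible class. The groups that do not have a given non-abelian simple group as a subquotient form another.

\begin{ithm}\label{thm:family}
Let $\Cl$ be admissible, and let $1\leq h\leq g$ be such that $\Sp_{2h}(\F_p)\notin\Cl$. Let $k=\bar\F_p$, let $Z$ be a connected smooth scheme of finite type over $W(k)$, and let $\A\to Z$ be a principally polarized abelian scheme. Suppose there is a point $z\in Z(k)$ such that
\begin{enumerate}
\item $\A_z\cong\Ell^g$ with the product polarization, where $\Ell$ is a supersingular elliptic curve, and
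\item the image of the Kodaira--Spencer map at $z$, a space of symmetric $g\times g$ matrices, contains all tridiagonal symmetric matrices.
\end{enumerate}
Then $\ed(\A[p]_{\CC_p}/Z_{\CC_p};\Cl)\geq g-h+1$.
\end{ithm}

The hypotheses hold for the Jacobians of curves near a chain of supersingular elliptic curves. Let $\M_g$ and $\Hy_g$ be the coarse moduli spaces of smooth curves and of hyperelliptic curves of genus $g$, and let $\M_g[n]$ and $\Hy_g[n]$ be their covers of symplectic level $n$.

\begin{icor}\label{cor:moduli}
Let $g,n\geq2$, let $p\mid n$ be prime, and let $\Cl$ and $h$ be as in Theorem \ref{thm:family}. Then
\[
\ed(\A_{g,n}/\A_g;\Cl)\geq g-h+1,\qquad \ed(\M_g[n]/\M_g;\Cl)\geq g-h+1.
\]
If $p$ is odd, the same bound holds for $\Hy_g[n]\to\Hy_g$.
\end{icor}

Theorem \ref{thm:main} is the solvable case, where one takes $h=1$ for $p\geq5$ and $h=2$ for $p=2,3$. For $p\geq5$ the resulting bound $g$ exceeds a third of $\dim\M_g$ and half of $\dim\Hy_g$. For such $p$ the corollary also constrains an \emph{arbitrary} accessory irrationality: if it reduces $\Phi_{g,n}$ to $g-h$ variables, then its monodromy group has $\PSp_{2h}(\F_p)$ as a subquotient. For example, $g$ variables are still needed after adjoining radicals and roots of equations of degree less than $p$, in any order and any number of times.

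The same degeneration computes the essential dimension at many primes that do not divide the level.

\begin{ithm}\label{thm:ell}
Let $g\geq2$, let $n>1$ be a power of a prime $p$, and let $\ell\neq p$ be an odd prime. If the order $f$ of $p$ modulo $\ell$ is odd, then
\[
\ed(\A_{g,n}/\A_g;\ell)=\lfloor g/f\rfloor .
\]
In particular, the value is $g$ when $\ell\mid p-1$.
\end{ithm}

Finally, \cite{FKW} treats congruence covers of many other locally symmetric varieties, including proper ones. For the compact ball quotients of Harris and Taylor \cite{HT}, which exist in every dimension, we obtain the best possible result. The notation is recalled in \ref{para:HT}.

\begin{ithm}\label{thm:ball}
Let $X$ be a geometric component of a Harris--Taylor Shimura variety with maximal level at the place $w$, whose reduction at $w$ contains a supersingular point. Let $X'\to X$ be the principal cover of level $w$. If the residue field of $w$ has at least $4$ elements, then
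\[
\ed(X'/X;\sol)=\dim X .
\]
\end{ithm}

One would like the corresponding equality for $\A_g$. It fails for $(g,n)=(2,2)$, since $\Sp_4(\F_2)\cong S_6$ and a sextic can be reduced to two parameters by radicals. For $p\geq5$ we have been unable to prove or disprove it, so the answer to Question \ref{q:main} is only located between $g$ and $\binom{g+1}2$. Our argument passes to an $\Sp_{2g}(\F_p)$-cover in characteristic $p$, where such covers have essential dimension at most $2g$. A quadratic bound would therefore need a different idea.

\medskip
\noindent{\bf Historical Remarks.}
\begin{enumerate}
\item Brosnan and Fakhruddin \cite{BF} reproved the main theorem of \cite{FKW} by the fixed point method. Further incompressibility theorems for congruence covers and isogenies appear in \cite{BF,FS,FKW3,KZ,Ch}. In all of them the accessory irrationalities are trivial or have degree prime to $p$. Lemma \ref{lem:tame} below is a valuation-theoretic form of the fixed point method of Reichstein and Youssin \cite{RY}.
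\item General classes of accessory irrationalities were formalized in \cite{FKW2}, and accessory irrationalities of bounded degree are studied in \cite{FW,Sh}. We know of no earlier lower bound greater than $1$ for the covers above that holds after every solvable base change. The use of non-solvable residue extensions to obstruct solutions by radicals goes back at least to P\'al \cite{Pa}. For the specialization of ordinary essential dimension, see \cite{BRV,RS}.
\item For $g=1$, the equation in \S\ref{ss:additive} gives the Drinfeld curve in the stable reduction of $X(p)$; see \cite{BW}. The computation on Lubin--Tate space in \S\ref{s:ball} is essentially the one by which Yoshida \cite{Yo} finds a Deligne--Lusztig variety there. Other additive equations with symplectic Galois group were found by Abhyankar \cite{Ab}. Hasse--Witt matrices near degenerate curves were studied by Koblitz \cite{Ko}.
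\end{enumerate}

\medskip
\noindent{\bf Idea of Proof.}
Radicals destroy tame inertia, so the local monodromy at the cusps is of no use here. However, a commutator of a wild inertia element with an element of the perfect part of the decomposition group survives every solvable extension. If that commutator is not central in the Galois group, then the valuation is nontrivial on every field of definition of the cover. Passing to the residue field therefore loses at least one variable.

To repeat this step we need a long chain of such valuations. At $p$-adic distance $|p|^{p/(p+1)}$ from the point $\Ell^g$, the $p$-torsion is unramified and reduces to the solutions of
\[
y^{(p^2)}+Ty^{(p)}+y=0,
\]
where $T$ is a symmetric matrix. Sending a diagonal entry of $T$ to infinity produces the required wild inertia and leaves the same equation with $g-1$ in place of $g$.

\section{Preliminary results}

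\subsection{Valuations}

\begin{para}\label{para:val}
For a field $L$ with algebraic closure $\bar L$, put $G_L=\Aut(\bar L/L)$. Valuations may have any rank, and all those we use have residue characteristic $p>0$. Given a valuation $v$ of $L$, we choose an extension to $\bar L$, again written $v$. For a subfield $F\subset \bar L$ we write $\kappa(F)$ for its residue field and $vF$ for its value group. Let $P\subset I\subset D\subset G_L$ be the wild inertia, inertia and decomposition groups. We use the following standard facts \cite[Ch.~3 and 5]{EP}.
\begin{enumerate}
\item $\kappa(\bar L)$ is an algebraic closure of $\kappa(L)$, and $D/I\cong G_{\kappa(L)}$. If $L_1/L$ is finite and normal, then so is $\kappa(L_1)/\kappa(L)$, and its automorphism group is a subquotient of $\Aut(L_1/L)$.
\item $P$ is the unique Sylow pro-$p$ subgroup of $I$, and $I/P$ is abelian. For a finite Galois extension $M/L$, the tame inertia group is dual to the prime-to-$p$ part of $vM/vL$. For $\ell\neq p$, a Sylow pro-$\ell$ subgroup of $I$ is isomorphic to $\Z_\ell^c$, where $c=\dim_{\F_\ell}vL/\ell vL$.
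\item If $y\neq0$ is separable over $L$ and fixed by $P$, then $v(y)$ has order prime to $p$ modulo $vL$. If also $v(y)\geq0$, its residue is separable over $\kappa(L)$.
\item For subfields $k\subset F$ one has Abhyankar's inequality
\[
\trdeg_{\kappa(k)}\kappa(F)+\dim_\Q\,(vF/vk)\otimes\Q\leq\trdeg_kF .
\]
\item If $\bar v$ is a valuation of $\kappa(L)$, the inertia group of the composite of $v$ and $\bar v$ is the preimage in $D$ of the inertia group of $\bar v$.
\end{enumerate}
A regular local ring is dominated by a valuation of its fraction field with the same residue field. To construct one, take orders of vanishing successively along a regular system of parameters.
\end{para}

\subsection{Essential dimension}

\begin{para}
Fix an admissible class $\Cl$. A \emph{$\Cl$-extension} is a finite normal extension, possibly inseparable, whose automorphism group lies in $\Cl$. Every finite group $H$ has a largest normal subgroup $R(H)$ lying in $\Cl$. It is characteristic, so it contains every subnormal subgroup of $H$ that lies in $\Cl$.

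Let $k$ be an algebraically closed field and $L$ an extension of $k$. Let $V$ be a continuous finite dimensional representation of $G_L$ over a finite field. A \emph{reduction} of $V$ is a pair $(L_1,F)$ such that $L_1\subset\bar L$ is a $\Cl$-extension of $L$, $k\subset F\subset L_1$, and the image of $G_{L_1\bar F}$ in $\GL(V)$ lies in $\Cl$. Here $\bar F$ is the algebraic closure of $F$ in $\bar L$. Put
\[
e(V)=\min\{\trdeg_kF:(L_1,F)\text{ is a reduction of }V\}.
\]
For representations over a residue field $\kappa(L)$, the base field is understood to be $\kappa(k)$.
\end{para}

\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}
\item If the image of $G_L$ in $\GL(V)$ is not in $\Cl$, then $e(V)\geq1$.
\item For every extension $L'/L$ we have $e(V|_{G_{L'}})\leq e(V)$. Equality holds if $L'/L$ is a $\Cl$-extension.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(L_1,k)$ is a reduction, the image of $G_L$ is an extension of two groups in $\Cl$. This proves (1). A reduction $(L_1,F)$ over $L$ gives a reduction $(L_1L',F)$ over $L'$. Conversely, let $L'/L$ be a $\Cl$-extension and $(L_1,F)$ a reduction over $L'$. The normal closure $L_2$ of $L_1/L$ is a compositum of $\Cl$-extensions of $L'$. Hence $L_2/L$ is a $\Cl$-extension, and $(L_2,F)$ is a reduction over $L$.
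\end{proof}

\begin{lemma}\label{lem:spec}
Let $v$ be a valuation of $L$, and let $\bar V$ be a subquotient of $V|_D$ on which $I$ acts trivially. Regard $\bar V$ as a representation of $G_{\kappa(L)}$. If $(L_1,F)$ is a reduction of $V$, then $(\kappa(L_1),\kappa(F))$ is a reduction of $\bar V$. In particular $e(\bar V)\leq e(V)$.
\end{lemma}

\begin{proof}
By \ref{para:val}(1), $\kappa(L_1)/\kappa(L)$ is a $\Cl$-extension, and $D\cap G_{L_1}$ surjects onto $G_{\kappa(L_1)}$. Let $J\subset D\cap G_{L_1}$ be the preimage of $G_{\kappa(L_1)\kappa(\bar F)}$. Restriction to $\bar F$ maps $J$ into the inertia group of $F$, which is prosolvable. The kernel lies in $G_{L_1\bar F}$. So the image of $J$ in $\GL(V)$ lies in $\Cl$. Its image in $\GL(\bar V)$ is a quotient of that group, which proves the first claim. The second follows from \ref{para:val}(4).
\end{proof}

\begin{cor}\label{cor:spec}
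Let $\mathbb V$ be an \'etale local system of vector spaces over a finite field on a smooth irreducible variety over an algebraically closed field of characteristic $p$. Let $\eta$ be the generic point and $x$ any point. Then $e(\mathbb V_x)\leq e(\mathbb V_\eta)$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:spec} to a valuation that dominates the local ring at $x$ and has the same residue field.
\end{proof}

The next proposition gives a condition under which specialization loses a variable.

\begin{prop}\label{prop:strict}
Suppose that $k$ has characteristic $p$, and that $V$ is a representation over $\F_q$ with image $H$, where $q$ is a power of $p$. Let $v$ be a valuation of $L$ that is trivial on $k$. Let $U_0\subset U\subset V$ be $D$-stable subspaces such that
\begin{enumerate}
\item $\dim U_0\leq1$;
\item $I$ acts trivially on $\bar V=U/U_0$, and $D$ acts irreducibly on $\bar V$ through a group that is not in $\Cl$;
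\item $P$ acts nontrivially on $U$;
\item $R(H)$ has order prime to $p$.
\end{enumerate}
Then $e(V)\geq e(\bar V)+1$.
\end{prop}

\begin{proof}
Let $(L_1,F)$ be a reduction of $V$. By Lemma \ref{lem:spec} and \ref{para:val}(4), it is enough to show that $v$ is nontrivial on $F$.

The pro-$p$ group $P$ acts trivially on $U_0$ and on $\bar V$. So $\sigma\mapsto\sigma-1$ defines a $D$-equivariant homomorphism
\[
\theta:P\longrightarrow\Hom(\bar V,U_0),
\]
which is nonzero by (3). Let $N$ be the subgroup of $D\cap G_{L_1}$ acting trivially on $U_0$. It is normal in $D$, with finite quotient in $\Cl$. By (2), $N$ acts nontrivially on $\bar V$. The $N$-invariants in the dual of $\bar V$ form a proper $D$-stable subspace, so they vanish. Hence $N$ has no nonzero invariants in $\Hom(\bar V,U_0)$.

Choose $\sigma\in P$ and $\delta\in N$ with $\delta\,\theta(\sigma)\neq\theta(\sigma)$, and put $\gamma=\delta\sigma\delta^{-1}\sigma^{-1}$. Both $P$ and $N$ are normal in $D$, so $\gamma\in P\cap G_{L_1}$. Since $\theta(\gamma)\neq0$, the image of $\gamma$ in $H$ is a nontrivial element of $p$-power order.

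Suppose $v$ is trivial on $F$. Then it is trivial on $\bar F$, so $\bar F$ injects into $\kappa(\bar L)$. The element $\gamma$ preserves $\bar F$ and lies in $I$, so it fixes $\bar F$ pointwise. Thus $\gamma\in G_{L_1\bar F}$. This group is normal in $G_{L_1}$, which is normal in $G_L$, and its image in $H$ lies in $\Cl$. So that image is contained in $R(H)$, contradicting (4).
\end{proof}

\begin{para}\label{para:attached}
We now return to covers. Let $X'\to X$ be a generically \'etale cover of an irreducible $K$-variety, and let $L$ be an extension of $K(X)$. We say that a representation $V$ of $G_L$ is \emph{attached} to $X'\to X$ if $G_{L'}$ acts on $V$ through $\{\pm1\}$ whenever $X'$ splits completely over a field $L'$ with $L\subset L'\subset\bar L$.

For an accessory irrationality $E\to X$, the definition of essential dimension provides a field $K\subset F\subset K(E)$ with
\[
\trdeg_KF=\ed(X'|_E/E)
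\]
such that $X'$ splits completely over $K(E)\bar F$.
\end{para}

\begin{lemma}\label{lem:compare}
If $V$ is attached to $X'\to X$, then $\ed(X'/X;\Cl)\geq e(V)$.
\end{lemma}

\begin{proof}
Suppose $\Mon(E/X)\in\Cl$, and take $F$ as in \ref{para:attached}. Embed $K(E)$ in $\bar L$ over $K(X)$. Let $L_1$ be the compositum of $L$ with the Galois closure of $K(E)/K(X)$. Then $(L_1,F)$ is a reduction of $V$.
\end{proof}

\begin{lemma}\label{lem:tame}
Let $V$ be attached to $X'\to X$, and let $\ell\neq p$ be an odd prime. Suppose $L$ has a valuation $v$ of residue characteristic $p$ such that the image of $I$ in $\GL(V)$ contains $(\Z/\ell)^m$. Then $\ed(X'/X;\ell)\geq m$.
\end{lemma}

\begin{proof}
Let $E\to X$ have degree prime to $\ell$, and take $F$ as in \ref{para:attached}. A Sylow pro-$\ell$ subgroup $S\subset I$ fixes some $K(X)$-embedding $K(E)\to\bar L$. Using that embedding, we get a homomorphism from $S$ to the inertia group of $F$. Its kernel fixes $K(E)\bar F$, so acts on $V$ through $\{\pm1\}$, and hence trivially. By \ref{para:val}(2), the image of $S$ in $\GL(V)$ is a subquotient of $\Z_\ell^c$ with $c=\dim vF/\ell vF$. Thus $m\leq c$. Since $vK$ is divisible, $c$ is at most the rational rank of $vF/vK$. This is at most $\trdeg_KF$ by \ref{para:val}(4).
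\end{proof}

\begin{para}
The covers in Corollary \ref{cor:moduli} and Theorem \ref{thm:ell} are defined over $\bar\Q$. An accessory irrationality and a compression over $K$ descend to an algebraically closed subfield of finite transcendence degree, and this subfield embeds in $\CC_p$. Neither step changes degrees or monodromy groups. So in proving lower bounds we may, and do, take $K=\CC_p$.
\end{para}

\section{Essential dimension and moduli of abelian varieties}

From now on $k=\bar\F_p$. For a column vector $y$, we write $y^{(p)}$ for the vector of $p$-th powers of its entries.

\subsection{A system of additive equations}\label{ss:additive}

\begin{para}
Let $\Sym_g$ be the affine space of symmetric $g\times g$ matrices over $k$. Consider the system
\begin{equation}\label{eq:system}
y^{(p^2)}+Ty^{(p)}+y=0 .
\end{equation}
Its leading terms are the $y_i^{p^2}$, and its Jacobian matrix is the identity. It therefore defines a finite \'etale group scheme of order $p^{2g}$ over $\Sym_g$. For a matrix $T$ over a field $L\supset k$, let $V_T\subset\bar L^g$ be the $\F_p$-space of solutions. Put
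\[
\langle y,y'\rangle=y\cdot y'^{(p)}-y^{(p)}\cdot y' \qquad (y,y'\in V_T).
\]
From \eqref{eq:system} and the symmetry of $T$ one finds $\langle y,y'\rangle^p=\langle y,y'\rangle$. So this is a Galois invariant alternating form with values in $\F_p$.

The vectors $\xi=(y,y^{(p)})$ satisfy $\xi^{(p)}=B\xi$, where $B=\left(\begin{smallmatrix}0&1\\-1&-T\end{smallmatrix}\right)$ is invertible. Solutions of such an equation that are independent over $\F_p$ are independent over $\bar L$, as one sees by applying Frobenius to a shortest relation. So an $\F_p$-basis of $V_T$ gives a basis of $\bar L^{2g}$, and the form is nondegenerate.

Let $T_g$ be the generic tridiagonal symmetric matrix. It has diagonal entries $t_1,\dots,t_g$ and entries $s_i$ in positions $(i,i+1)$ and $(i+1,i)$. Put
\[
L_g=k(t_1,\dots,t_g,s_1,\dots,s_{g-1}),\qquad V_g=V_{T_g}.
\]
\end{para}

\begin{lemma}\label{lem:monodromy}
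The image of $G_{L_g}$ in $\GL(V_g)$ is $\Sp_{2g}(\F_p)$. All coordinates of a nonzero element of $V_g$ are nonzero.
\end{lemma}

\begin{proof}
Let $\Sigma\to\Aff^{2g-1}$ be the finite \'etale scheme of nonzero solutions over the space of tridiagonal symmetric matrices. Every component of $\Sigma$ has dimension $2g-1$. Where $y_i\neq0$, the $i$-th equation expresses $t_i$ in terms of $y$ and $s$. So the open subset where all $y_i\neq0$ is isomorphic to $\mathbb G_m^g\times\Aff^{g-1}$.

Let $J$ be a nonempty proper subset of $\{1,\dots,g\}$. The locus where $y_i=0$ exactly for $i\in J$ embeds in the $(2g-1)$-dimensional affine space with coordinates $(y_i)_{i\notin J}$, $(t_i)_{i\in J}$ and $s$. Choose $i\in J$ adjacent to an index outside $J$. The locus satisfies the nontrivial equation $s_{i-1}y_{i-1}^p+s_iy_{i+1}^p=0$, with undefined terms omitted. So it has dimension less than $2g-1$. This proves the second assertion and shows that $\Sigma$ is irreducible. Hence the Galois group is transitive on $V_g\smallsetminus\{0\}$.

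For $g=1$, the polynomial $y^{p^2}+t_1y^p+y$ has a root of valuation $-1/(p^2-p)$ at $t_1=\infty$. Its Galois group therefore contains an element of order $p$, which is a transvection in $\SL_2(\F_p)$. For general $g$, the Galois group is the monodromy group over $\Aff^{2g-1}$. Restricting to the line $s=0$, $t_2=\dots=t_g=0$ shows that it too contains a transvection. By transitivity it contains all transvections, and these generate $\Sp_{2g}(\F_p)$.
\end{proof}

\begin{prop}\label{prop:charp}
If $\Sp_{2h}(\F_p)\notin\Cl$ and $g\geq h$, then $e(V_g)\geq g-h+1$.
\end{prop}

\begin{proof}
For $g=h$ this follows from Lemmas \ref{lem:monodromy} and \ref{lem:basic}(1). Let $g>h$, and let $v$ be the discrete valuation of $L_g$ at $t_1=\infty$, with $v(t_1)=-1$. Deleting the first row and column of $T_g$ gives a copy of $T_{g-1}$, and $\kappa(L_g)=L_{g-1}(s_1)$. Let $V'$ be the restriction of $V_{g-1}$ to this residue field. Its image is still $\Sp_{2g-2}(\F_p)$. Specializing to $s_1=0$ gives $e(V')\geq e(V_{g-1})$, by Corollary \ref{cor:spec}.

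Let $U\subset V_g$ be the subspace of solutions whose coordinates all have valuation $\geq0$. The first equation of the system is
\begin{equation}\label{eq:first}
y_1^{p^2}+t_1y_1^p+s_1y_2^p+y_1=0 .
\end{equation}
It shows that $v(y_1)\geq1/p$ for $y\in U$. Reducing the other equations, we obtain a $D$-equivariant linear map
\[
r:U\longrightarrow V',\qquad y\longmapsto(\bar y_2,\dots,\bar y_g).
\]

We claim that $r$ is surjective. Choose $\tau$ with $\tau^p=1/t_1$, and substitute $y_1=\tau\eta$. Then \eqref{eq:first} becomes
\[
\tau^{p^2}\eta^{p^2}+\eta^p+s_1y_2^p+\tau\eta=0 .
\]
Let $\mathcal O\subset\bar L_g$ be the strict henselization of the valuation ring of $L_g(\tau)$. Our $g$ equations in $\eta,y_2,\dots,y_g$ define a closed subscheme of $\Aff^g_{\mathcal O}$. Its special fibre is given by the equations of $V'$ together with $\eta^p=-s_1y_2^p$. So the special fibre is finite, and its geometric points correspond bijectively to $V'$. By Krull's theorem, each of its points lies on a component of dimension one that dominates $\operatorname{Spec}\mathcal O$. Such a component is finite over $\mathcal O$, because $\mathcal O$ is henselian. It yields an element of $U$ with the given reduction, proving the claim.

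Put $U_0=\ker r$. We check the hypotheses of Proposition \ref{prop:strict}.

(1) If $y\in U_0$ and $y'\in U$, then $\langle y,y'\rangle\in\F_p$ has positive valuation, so it is zero. Hence $\dim U_0\leq2g-\dim U=2-\dim U_0$.

(2) The group $I$ acts trivially on $U/U_0=V'$, and $D$ acts through $\Sp_{2g-2}(\F_p)$. This action is irreducible. The group contains $\Sp_{2h}(\F_p)$, so it is not in $\Cl$.

(3) Take $y\in U\smallsetminus U_0$. By Lemma \ref{lem:monodromy}, $\bar y_2\neq0$. Then \eqref{eq:first} gives $v(y_1)=1/p$, so $P$ does not fix $y$, by \ref{para:val}(3).

(4) Since $g\geq2$, a normal subgroup of $\Sp_{2g}(\F_p)$ is central or has index at most $2$. One of the second kind is not in $\Cl$. The centre has order prime to $p$.

We conclude that $e(V_g)\geq e(V')+1\geq e(V_{g-1})+1$, and the result follows by induction.
\end{proof}

\subsection{Monodromy of $p$-torsion near a superspecial point}

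\begin{para}\label{para:setup}
Let $\A\to Z$ and $z$ be as in Theorem \ref{thm:family}, assuming only condition (1) for now. Write $W=W(k)$. Since $Z$ is smooth and connected and has a $W$-point, $Z_{\CC_p}$ is irreducible. Choose \'etale coordinates $z_1,\dots,z_b$ centred at $z$. The complete local ring at $z$ is $R=W[[z_1,\dots,z_b]]$, with maximal ideal $\mathfrak m$.

As $\Ell$ is supersingular, we can choose a parameter $x$ on its formal group with $[p](x)=x^{p^2}+\cdots$. Let $\omega$ be the invariant differential equal to $dx$ at the origin, and complete it to a basis $\omega,\eta$ of $H^1_{\mathrm{dR}}(\Ell)$. This gives a basis $\omega_i,\eta_i$ of $H^1_{\mathrm{dR}}(\Ell^g)$. Extend the $\omega_i$ to local sections of the Hodge bundle. The Kodaira--Spencer map $\KS:T_zZ_k\to\Sym_g(k)$ is defined by
\[
\nabla_\partial\omega_i\equiv\sum_j\KS(\partial)_{ij}\,\eta_j\pmod{\omega_1,\dots,\omega_g}
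\]
at $z$, where $\nabla$ is the Gauss--Manin connection.

Lift the product coordinates to coordinates $x=(x_1,\dots,x_g)$ on the formal group of $\A$ over $R$. Modulo $p$, multiplication by $p$ is Frobenius followed by the Verschiebung $\mathrm{Ver}$. Hence
\begin{equation}\label{eq:pseries}
[p](x)=p\,\alpha(x)+\beta(x^{(p)}),\qquad \alpha(x)=x+\cdots,\quad \beta(x)=Hx+\cdots,
\end{equation}
where $\alpha,\beta\in R[[x]]^g$, the series $\beta$ lifts $\mathrm{Ver}$, and $H$ is a $g\times g$ matrix over $R$. Modulo $\mathfrak m$, the $i$-th component of $\beta$ is $x_i^p$ plus terms of higher degree.
\end{para}

\begin{lemma}\label{lem:HW}
There is $c\in k^\times$ such that
\[
H\equiv c\sum_a z_a\KS(\partial/\partial z_a)\pmod{pR+\mathfrak m^2}.
\]
\end{lemma}

\begin{proof}
Work over $R/p$, and let $\omega_i$ be the invariant differential equal to $dx_i$ at the origin. Then $\mathrm{Ver}^*\omega_i=\sum_jH_{ij}\omega_j^{(p)}$. The map $\mathrm{Ver}^*$ on de Rham cohomology is horizontal, and the Frobenius pullbacks $\omega_j^{(p)}$ are horizontal sections. So
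\[
\sum_j\partial(H_{ij})\,\omega_j^{(p)}=\mathrm{Ver}^*(\nabla_\partial\omega_i).
\]
On $H^1_{\mathrm{dR}}(\Ell)$, the map $\mathrm{Ver}^*$ has image $k\omega^{(p)}$, and it kills $\omega$ since $\Ell$ is supersingular. Thus $\mathrm{Ver}^*\eta=c\,\omega^{(p)}$ with $c\neq0$. Evaluating at $z$ gives $H(z)=0$ and $\partial H=c\KS(\partial)$.
\end{proof}

\begin{prop}\label{prop:residue}
There is an extension $L$ of the function field of $Z_{\CC_p}$, with a valuation extending that of $\CC_p$, such that $\kappa(L)=k(u_1,\dots,u_b)$ is purely transcendental, $\A[p](\bar L)$ is unramified, and
\[
\A[p](\bar L)\cong V_T\quad\text{as representations of }G_{\kappa(L)},\qquad T=c\sum_au_a\KS(\partial/\partial z_a).
\]
\end{prop}

\begin{proof}
Choose $\pi\in\CC_p$ with $\pi^{p^2-1}=p$, and put $\varepsilon=\pi^{p^2-p}$. Then $|p|<|\varepsilon|<1$. Let $L$ be the completion of $\CC_p(u_1,\dots,u_b)$ for the Gauss valuation, and map $R$ to its valuation ring by $z_a\mapsto\varepsilon u_a$. The images of the $z_a$ are algebraically independent over $\CC_p$, so $L$ contains the function field of $Z_{\CC_p}$. The image of $\mathfrak m$ is divisible by $\varepsilon$.

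Consider $\Psi(y)=\pi^{-p^2}[p](\pi y)$. The first term of \eqref{eq:pseries} contributes $y$ plus multiples of $\pi$. A monomial of degree $j$ in $\beta$ with coefficient $\lambda$ contributes a monomial with coefficient $\lambda\pi^{pj-p^2}$. There are four cases.
\begin{itemize}
\item The terms with $j=1$ give $(H/\varepsilon)y^{(p)}$. This reduces to $Ty^{(p)}$, by Lemma \ref{lem:HW}.
\item For $1<j<p$ we have $\lambda\in\mathfrak m$, so the coefficient is divisible by $\pi^{p(j-1)}$.
\item The terms with $j=p$ reduce to $y^{(p^2)}$.
\item For $j>p$ the coefficient is divisible by $\pi^{p(j-p)}$.
\end{itemize}
So the coefficients of $\Psi$ are integral and tend to zero, and $\Psi$ reduces to the left side of \eqref{eq:system}.

By Hensel's lemma, each of the $p^{2g}$ elements of $V_T$ lifts uniquely to a zero $y$ of $\Psi$ in an unramified extension of $L$. The points $x=\pi y$ are distinct $p$-torsion points of $\A$, so they are all of them. This bijection is Galois equivariant. It is additive, because in the coordinates $y$ the formal group law reduces to addition.
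\end{proof}

\begin{cor}\label{cor:e}
Under the hypotheses of Theorem \ref{thm:family}, $e(\A[p](\bar L))\geq g-h+1$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:spec} and Proposition \ref{prop:residue}, $e(\A[p](\bar L))\geq e(V_T)$. By hypothesis, some linear subspace of $T_zZ_k$ maps isomorphically onto the tridiagonal symmetric matrices. Corollary \ref{cor:spec}, applied at its generic point, gives $e(V_T)\geq e(V_g)$. Now use Proposition \ref{prop:charp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
The representation $\A[p](\bar L)$ is attached to the cover $\A[p]_{\CC_p}\to Z_{\CC_p}$. Apply Corollary \ref{cor:e} and Lemma \ref{lem:compare}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moduli} for $\A_g$, and of Theorem \ref{thm:main}]
Let $N\geq3$ be prime to $p$. Take for $Z$ a component of the fine moduli scheme of level $N$ over $W$ that contains a point $z$ with $\A_z=\Ell^g$. It is smooth, and $\KS$ is an isomorphism \cite[Ch.~III, \S9]{FC}. So Corollary \ref{cor:e} applies.

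The map $Z_{\CC_p}\to\A_g$ is dominant, so $L$ contains the function field of $\A_g$. Suppose $\A_{g,n}\to\A_g$ splits over $L'\supset L$, and let $\mathcal B$ be a symplectic basis of $\A[n](\bar L)$. For $\sigma\in G_{L'}$, the pairs $(\A,\mathcal B)$ and $(\A,\sigma\mathcal B)$ are isomorphic over $\bar L$. The generic principally polarized abelian variety has automorphism group $\{\pm1\}$, so $\sigma\mathcal B=\pm\mathcal B$. Hence $\A[p](\bar L)$ is attached to $\A_{g,n}\to\A_g$, and Lemma \ref{lem:compare} gives the bound.

Theorem \ref{thm:main} follows, since $\SL_2(\F_p)$ is not solvable for $p\geq5$ and $\Sp_4(\F_p)$ is never solvable.
\end{proof}

\subsection{Moduli spaces of curves}

\begin{para}
Let $g\geq2$, and let $C_0=\Ell_1\cup\dots\cup\Ell_g$ be a chain of $g$ copies of $\Ell$. It is a stable curve whose Jacobian is $\Ell^g$ with the product polarization. If $p$ is odd, we glue at $2$-torsion points. The maps $-1$ on the components then define an involution $\iota_0$ of $C_0$.
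\end{para}

\begin{lemma}\label{lem:chain}
Every tridiagonal symmetric matrix is the Kodaira--Spencer class of the Jacobian of a first order deformation of $C_0$. If $p$ is odd, the deformation can be chosen so that $\iota_0$ lifts.
\end{lemma}

\begin{proof}
Suppose first that $g=2$, so that $C_0$ is a theta divisor on $\Ell^2$. Let $B$ be a first order deformation of $\Ell^2$ as a principally polarized abelian surface. The line bundle $\mathcal O(C_0)$ lifts to $B$. Its section lifts too, since $H^1(\mathcal O(C_0))=0$. The zero scheme $C\subset B$ is a flat deformation of $C_0$. The map $\Pic^0(B)\to\Pic^0(C)$ is an isomorphism, because it is one on the closed fibre. Thus the map from first order deformations of $C_0$ to those of its polarized Jacobian is surjective. Both spaces have dimension $3$, so it is bijective.

The automorphism $-1$ acts trivially on the target of this map. So for odd $p$, $\iota_0$ acts trivially on the source and lifts to every first order deformation. The lift is unique, and hence is an involution.

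For general $g$, by linearity it suffices to realize the matrices supported in rows and columns $i,i+1$. Deform the subcurve $\Ell_i\cup\Ell_{i+1}$ as above. Lift the points where it meets the rest of $C_0$, and attach the trivial deformation of the rest along these lifts. The Jacobian of the result is the product of the Jacobians of the pieces, so it has the required class. For odd $p$, the fixed scheme of the involution is \'etale in the smooth locus. We may then choose the lifted points to be fixed, and $\iota_0$ lifts to the whole curve.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moduli} for $\M_g$ and $\Hy_g$]
For $\M_g$, let $Z$ be a connected \'etale neighbourhood of $C_0$ in the smooth $W$-stack of stable curves of compact type. Let $\A$ be the relative Jacobian. Then $Z_{\CC_p}$ dominates $\M_g$.

For $\Hy_g$ and $p$ odd, take instead an \'etale neighbourhood of $(C_0,\iota_0)$ in the stack of such curves equipped with an involution. Its deformation space is the fixed scheme of $\iota_0$ in that of $C_0$, and is smooth over $W$ because $2$ is invertible. No node persists over $Z$. Indeed, if the $i$-th node did, the Jacobian would be a product, and the $(i,i+1)$ entry of $\KS$ would vanish, contrary to Lemma \ref{lem:chain}. By rigidity the involution acts as $-1$ on the Jacobian. So the generic curve is smooth and hyperelliptic. A dense open subset of $Z_{\CC_p}$ is then \'etale over the stack of hyperelliptic curves, and dominates $\Hy_g$.

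In both cases Lemma \ref{lem:chain} allows us to apply Corollary \ref{cor:e}. The automorphisms of the generic curve act on its Jacobian through $\{\pm1\}$. As for $\A_g$, it follows that $\A[p](\bar L)$ is attached to the cover of level $n$. We conclude by Lemma \ref{lem:compare}.
\end{proof}

\subsection{Primes not dividing the level}

Let $\ell$ and $f$ be as in Theorem \ref{thm:ell}.

\begin{lemma}\label{lem:cyclic}
There is a closed embedding $u\mapsto T_0(u)$ of $\Aff^1$ in $\Sym_f$ with the following property. Some coordinate of some element of $V_{T_0(u)}$ has valuation $c_1v(1/u)$ at $u=\infty$, where $c_1\in\Q$ has denominator divisible by $\ell$, after an $\F_p$-linear change of the coordinates $y$.
\end{lemma}

\begin{proof}
Take indices modulo $f$, and put $a_1=1$ and $a_2=\dots=a_f=\ell$. Define a matrix $T_1$ by $(T_1y)_i=u^{a_i}y_{i-1}$. It is self-adjoint for the form $\sum_iy_iy'_{f+1-i}$. This form is symmetric, nondegenerate and of odd rank, so a scalar multiple of it has an orthonormal basis over $\F_p$. Hence $T_1$ is conjugate under $\GL_f(\F_p)$ to a symmetric matrix $T_0$. This change of coordinates commutes with Frobenius, so we may work with $T_1$. The map is a closed embedding because $u$ is an entry of $T_1$.

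Put
\[
c_i=\frac{a_i+pa_{i-1}+\dots+p^{f-1}a_{i-f+1}}{p^f-1}>0,
\]
so that $c_i=pc_{i-1}-a_i$. Substituting $y_i=u^{-c_i}\eta_i$ in \eqref{eq:system} gives
\[
u^{-(p^2-1)c_i}\eta_i^{p^2}+\eta_{i-1}^p+\eta_i=0 .
\]
At $u=\infty$ this reduces to the \'etale system $\eta_i=-\eta_{i-1}^p$, which has a solution with all $\eta_i\neq0$. By Hensel's lemma there is a solution $y$ with $v(y_1)=c_1v(1/u)$. The numerator displayed for $c_1$ is $1$ modulo $\ell$, while $\ell\mid p^f-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
Put $m=\lfloor g/f\rfloor$. Let $T$ be the block diagonal $g\times g$ matrix with blocks $T_0(u_1),\dots,T_0(u_m)$ and a zero block. Give $k(u_1,\dots,u_m)$ the lexicographic valuation with value group $\Z^m$ and basis $v(1/u_1),\dots,v(1/u_m)$. By Lemma \ref{lem:cyclic}, the value group of the splitting field of $V_T$ contains $c_1\Z^m$. So by \ref{para:val}(2), the image of inertia in $\GL(V_T)$ contains $(\Z/\ell)^m$.

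Take $Z$ as in the proof of Theorem \ref{thm:main}, and $L$ as in Proposition \ref{prop:residue}. Then $\kappa(L)$ is the function field of $\Sym_g$. Compose three valuations: that of $L$; a valuation of $\kappa(L)$ centred at $T$ with residue field $k(u_1,\dots,u_m)$; and the one just described. By \ref{para:val}(5), the image in $\GL(\A[p](\bar L))$ of the inertia group of the composite contains $(\Z/\ell)^m$. Lemma \ref{lem:tame} gives $\ed(\A_{g,n}/\A_g;\ell)\geq m$.

For the upper bound, let $S$ be a Sylow $\ell$-subgroup of the Galois group of $\A_{g,n}\to\A_g$. Since $n$ is a power of $p$ and $\ell\nmid 2p$, it is isomorphic to a Sylow subgroup of $\Sp_{2g}(\F_p)$. As $f$ and $\ell$ are odd, the $\ell$-part of $\prod_{i\leq g}(p^{2i}-1)$ equals that of $(p^f-1)^m\,m!$. So $S$ embeds in
\[
\F_{p^f}^\times\wr S_m\subset\GL_g(\F_p)\subset\Sp_{2g}(\F_p).
\]
This wreath product has a faithful $m$-dimensional representation over $K$, so every $S$-cover has essential dimension at most $m$ \cite{BR}. Now take $E=\A_{g,n}/S$, which has degree prime to $\ell$ over $\A_g$.
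\end{proof}

\section{Congruence covers of ball quotients}\label{s:ball}

\subsection{Shimura varieties}

\begin{para}\label{para:HT}
We recall what we need from \cite[\S\S III.1, III.4]{HT}. The Shimura varieties considered there come from a division algebra of degree $m+1\geq2$ over a CM field. The unitary group has signature $(m,1)$ at one real place and is definite at the others. For sufficiently small level, the geometric components are smooth projective quotients of the complex $m$-ball.

Let $w\mid p$ be the distinguished place of the CM field fixed in \emph{loc.~cit.} It is split over the totally real subfield, and it splits the algebra. Write $\mathcal O_w$ for the completed ring of integers, $\varpi$ for a uniformizer and $\F_q$ for the residue field. When the level at $w$ is maximal, there is a smooth proper model over $\mathcal O_w$. It carries a one-dimensional Barsotti--Tate $\mathcal O_w$-module $\mathcal G$ of height $m+1$. On the generic fibre, the \emph{principal cover of level $w$} parametrizes bases of $\mathcal G[\varpi]$.

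A point of the special fibre is \emph{supersingular} if $\mathcal G$ is connected there. Such points exist, and the complete local ring at one of them is the universal deformation ring of $\mathcal G$ \cite[\S III.4]{HT}. By \cite[\S4]{Dr}, this is a power series ring in variables $z_1,\dots,z_m$ over the completed maximal unramified extension of $\mathcal O_w$. The coordinates can be chosen so that, with $z_{m+1}=1$,
\begin{equation}\label{eq:LT}
[\varpi](x)\equiv z_ix^{q^i}\pmod{\varpi,z_1,\dots,z_{i-1},x^{q^i+1}}\qquad(1\leq i\leq m+1).
\end{equation}
We take geometric components over $\CC_p$, using an embedding that induces $w$.
\end{para}

\subsection{Congruence covers}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Let $\Cl$ be the class of solvable groups, and put $d=m+1$. Choose $\pi\in\CC_p$ with $\pi^{q^d-1}=\varpi$. Let $L$ be the completion of $\CC_p(u_1,\dots,u_m)$ for the Gauss valuation, and specialize $z_i\mapsto\pi^{q^d-q^i}u_i$. This is the Gauss point of an $m$-dimensional closed polydisc inside a residue disc of $X$. It is Zariski dense, so $L$ contains the function field of $X$.

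By \eqref{eq:LT}, for $i\leq m$ and $q^i\leq j<q^{i+1}$, the coefficient of $x^j$ in $[\varpi](x)$ becomes divisible by $\pi^{q^d-q^i}$. Using \eqref{eq:LT} again for $j=q^i$, we see that $\pi^{-q^d}[\varpi](\pi y)$ is integral and reduces to
\[
y+u_1y^q+\dots+u_my^{q^m}+y^{q^d}.
\]
Let $\bar V$ be the $\F_q$-space of roots of this polynomial. As in Proposition \ref{prop:residue}, $\mathcal G[\varpi](\bar L)$ is unramified and isomorphic to $\bar V$. By Lemmas \ref{lem:compare} and \ref{lem:spec}, it remains to prove that $e(\bar V)\geq m$.

For $j\geq1$, let $N_j$ be the space of roots of
\[
a_0y+a_1y^q+\dots+a_{j-1}y^{q^{j-1}}+y^{q^j}
\]
over $k(a_0,\dots,a_{j-1})$. By Dickson's theorem \cite{Di}, the Galois group of this polynomial is $\GL_j(\F_q)$. After adjoining a $(q^d-1)$-th root of $a_0$ and rescaling $y$, the representation $N_d$ becomes a base change of $\bar V$. So $e(\bar V)\geq e(N_d)$, by Lemma \ref{lem:basic}(2). Since $q\geq4$, the group $\GL_2(\F_q)$ is not solvable, and $e(N_2)\geq1$.

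For $j\geq3$ we apply Proposition \ref{prop:strict} to $U=V=N_j$ and the $a_0$-adic valuation. All roots are integral, and $y\mapsto\bar y^q$ maps $N_j$ onto a copy of $N_{j-1}$ with one-dimensional kernel. This gives conditions (1) and (2). A nonzero residue $\bar y$ is a root of
\[
a_1+a_2y^{q^2-q}+\dots+y^{q^j-q},
\]
which is irreducible and inseparable over $k(a_1,\dots,a_{j-1})$. So (3) follows from \ref{para:val}(3). Condition (4) holds because the largest solvable normal subgroup of $\GL_j(\F_q)$ is its centre.

Thus $e(N_j)\geq e(N_{j-1})+1$ for $j\geq3$, and $e(\bar V)\geq e(N_d)\geq d-1=\dim X$.
\end{proof}

\end{document}
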